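\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\slim}{\operatorname*{s-lim}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Atoms in a time-periodic field]{Asymptotic completeness for atoms and molecules in a time-periodic electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for $N$ electrons with Coulomb interactions, in the presence of fixed nuclei and of a time-periodic electric field with mean zero. The number of electrons and the strength and period of the field are arbitrary, and no spectral assumption is made. The main step is the $L^2$ integrability in time of a local energy in the region $|x_j|\sim t$, which holds without any bound on the total energy.
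\end{abstract}
\maketitle

\section{Introduction}

We study the Schr\"odinger equation
\begin{equation}\label{eq}
i\partial_tu=H(t)u,\qquad u(s)=f\in L^2(\R^{3N}),
\end{equation}
where, with $p_j=-i\nabla_{x_j}$,
\begin{equation}\label{H}
H(t)=\sum_{j=1}^N\Big(\frac12p_j^2-\sum_{k=1}^{N'}\frac{Z_k}{|x_j-R_k+c(t)|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}.
\end{equation}
The data satisfy
\begin{equation}\label{hyp}
\begin{array}{l}
(i)\ Z_k\in\R \text{ and } R_k\in\R^3,\\
(ii)\ c\in C^2(\R,\R^3),\\
(iii)\ c(t+T)=c(t)\text{ for some }T>0.
\end{array}
\end{equation}
This is the AC-Stark model of an atom or a molecule with fixed nuclei, written in the frame which oscillates with a free electron (see Section 8). We denote its propagator by $U(t,s)$.

Let $I\subset\{1,\dots,N\}$. We write $H_I(t)$ and $U_I(t,s)$ for the Hamiltonian and the propagator of the ion which has only the electrons $j\in I$. Let $P_I$ be the orthogonal projection on the closed span of the eigenvectors of the monodromy operator $U_I(T,0)$. For $I=\varnothing$ we set $U_I=P_I=1$ on $\mathbb C$. With $Z=\sum Z_k$, the remaining electrons feel at large distance the potential
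\[
V_I(x)=-\sum_{j\notin I}\frac{Z-|I|}{|x_j|}+\sum_{i<j,\ i,j\notin I}\frac1{|x_i-x_j|}.
\]
The corresponding Dollard evolution is
\[
D_I(t)=\exp\Big(-\frac{it}2\sum_{j\notin I}p_j^2-iV_I(p)\log t\Big).
\]
We prove that every solution of \eqref{eq} splits into bound states of ions and outgoing electrons.

\begin{Thm}\label{main}
Let $N\geq1$ and assume \eqref{hyp}. For every $I\subset\{1,\dots,N\}$ the limit
\[
\Omega_I=\slim_{t\to+\infty}U(0,t)\big(U_I(t,0)P_I\otimes D_I(t)\big)
\]
exists. The ranges of these operators are mutually orthogonal, and
\[
L^2(\R^{3N})=\bigoplus_I\operatorname{Ran}\Omega_I.
\]
\end{Thm}

\begin{rem}
We have $U(T,0)\Omega_I=\Omega_I\big(U_I(T,0)\otimes e^{-iT\sum_{j\notin I}p_j^2/2}\big)$, so $U(T,0)$ has no singular continuous spectrum. Theorem \ref{main} also shows that every electron has a finite asymptotic velocity. This is not obvious, because the field can supply any amount of energy near the nuclei, and collisions far from the nuclei can send electrons back to them.
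\end{rem}

\begin{rem}
The proof uses that the nuclei are fixed and that the other particles repel each other. We do not treat nuclei of finite mass, and we do not claim that the expectation of $H(t)$ stays bounded.
\end{rem}

For time-independent many-body systems with Coulomb forces, asymptotic completeness is due to Derezi\'nski \cite{De} and to Sigal and Soffer \cite{SS}. For two-body time-periodic systems it was proved by Yajima \cite{Y1} and Howland \cite{Ho} in the short-range case, and by Kitada and Yajima \cite{KiY} in the long-range case. Korotyaev \cite{Ko} and Nakamura \cite{Na} treated three bodies with potentials of very short range, and Yajima \cite{Y2} obtained energy bounds for $N$ bodies with small potentials. Adachi \cite{A1} proved completeness for $N$ bodies in a periodic field whose mean is not zero.

For fields with mean zero, the spectral theory was developed by M{\o}ller and Skibsted \cite{MS}; see also \cite{A2}. For short-range potentials, Skibsted \cite{Sk} recently showed that the ranges of the wave operators span the subspace of states with finite asymptotic energy. Both \cite{A2} and \cite{Sk} record completeness for three or more bodies as an open problem, even for short-range potentials. To our knowledge Theorem \ref{main} is new for every $N\geq2$, and in particular for helium.

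Our scheme has a parallel in the work of Kian \cite{Ki} on the wave equation with a localized time-periodic perturbation, which builds on Burq \cite{Bu}. There the lack of energy conservation is compensated by the $L^2$ integrability of the local energy. One writes $u=\chi u+(1-\chi)u$, and the commutator with $\chi$ becomes an admissible source for a time-independent exterior equation. Here we place the cut-off at $|x_j|\sim t$, and the exterior equation is a static Coulomb system.

The new part is the integrability estimate, Theorem \ref{le}. It is a version of the propagation estimate of Graf \cite{Gr} which needs no energy cut-off. We combine a bounded escape function for each electron with a Morawetz multiplier for each pair. Collisions at low relative speed are controlled by the repulsion, as in Lavine \cite{La}. Collisions at high relative speed are weak, by a smoothing estimate of the type of Kato and Yajima \cite{KaY}.

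Sections 2 and 3 contain these estimates, except for one commutator bound which is postponed to Section 7. In Section 4 we separate the outgoing electrons by the method of Deift and Simon \cite{DS}. In Section 5 we treat the other electrons, adapting the convexity argument of \cite{De} and the ergodic argument of Enss and Veseli\'c \cite{EV}. Theorem \ref{main} is proved in Section 6, and Section 8 gives examples.

\section{Local smoothing estimates}

Besides \eqref{H} we need the \emph{split Hamiltonians}
\begin{equation}\label{split}
H_I(t)+H_I^{\rm out}+W(t,x),\qquad H_I^{\rm out}=\sum_{j\notin I}\frac12p_j^2+V_I(x).
\end{equation}
Here $W$ is real, smooth in $x$, piecewise $C^1$ in $t$, bounded together with these derivatives, and $|\nabla_xW|\leq Ct^{-2}$. A \emph{group} is the set of all electrons for \eqref{H}, and either $I$ or its complement for \eqref{split}. The second group has one static nucleus at the origin. In Sections 2, 3 and 7, $u$ solves any of these equations for $t\geq1$, and the indices of electrons run over one group.

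After a translation of each group the nuclei are at rest, and the generator has domain $H^2$ and is piecewise $C^1$ in $t$. Hence the propagator exists and preserves $H^2$, by Kato's theorem. We compute with solutions in $H^2$ and conclude by density.

We write $\jp x=(1+|x|^2)^{1/2}$, $\re A=(A+A^*)/2$, and
\[
x_{ij}=x_i-x_j,\qquad r_{ij}=|x_{ij}|,\qquad p_{ij}=\tfrac12(p_i-p_j).
\]
Let $\D\Phi=\partial_t\Phi+i[H,\Phi]$, and let $\D_0\Phi$ be the same expression with $H$ replaced by the kinetic energy. For the Weyl quantization, $\D_0\Op(\phi)=\Op(D_0\phi)$ with $D_0=\partial_t+\xi\cdot\nabla_x$. Put
\[
\cR(u)=\|u\|^2+\sum_r\|r^{-1}u\|^2,
\]
where $r$ runs over the distances between two electrons, or between an electron and a nucleus.

The Coulomb singularities are handled by the identity of forms
\begin{equation}\label{id}
[r^{-1},\Phi]=r^{-1}[\Phi,r]\,r^{-1}.
\end{equation}
We call a bounded operator $\Phi$ \emph{regular} if $\|[a,\Phi]\|\leq C\|\nabla a\|_\infty$ for all Lipschitz functions $a$. If $\phi$ is bounded with all its derivatives, then $\Op(\phi)$ is regular: write $a$ as its mollification plus a bounded function. A dilation which multiplies momenta by $v$ divides the constant $C$ by $v$.

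On $\R^3$ consider the weight
\[
m(x)=\sum_{k\geq0}2^{-k/2}\big((4^k+|x|^2)^{1/2}-2^k\big).
\]
Using $-\Delta^2\jp x=15\jp x^{-7}$ and summing, we get
\begin{equation}\label{m}
\begin{gathered}
|\partial^\alpha\nabla m|\leq C_\alpha\jp x^{-|\alpha|},\qquad x\cdot\nabla m\geq|x|^2/\jp x,\qquad x\cdot m''x\leq C\jp x^{1/2},\\
m''\geq C^{-1}\jp x^{-3/2},\qquad -\Delta^2m\geq C^{-1}\jp x^{-7/2}.
\end{gathered}
\end{equation}
Fix a smooth radial function $0\leq\beta\leq1$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Set $\gamma_\nu=\re\big((\nabla m)(\nu x)\cdot p\big)$, $\beta_\nu=\beta(p/\nu)-\beta(2p/\nu)$, and
\[
\Gamma^-=\beta(p)\gamma_1\beta(p),\qquad \Gamma^+=\sum_{\nu=2,4,8,\dots}\nu^{-1}\beta_\nu\gamma_\nu\beta_\nu.
\]

\begin{lem}\label{mor}
The operators $\Gamma^\pm$ are regular, and
\begin{align}
\big\|p\jp p^{-1}|x|^{-1}\beta(p)f\big\|^2+\big\|\jp x^{-1}|x|^{-1}\beta(p)f\big\|^2&\leq C\jp{f,i[p^2,\Gamma^-]f},\label{low}\\
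\big\||x|^{-1}(1-\beta(p))f\big\|^2&\leq C\jp{f,i[p^2,\Gamma^+]f}.\label{high}
\end{align}
\end{lem}

\begin{proof}
The symbol of $\Gamma^-$ is bounded with all its derivatives. The terms of $\Gamma^+$ are almost orthogonal dilates of one regular operator, and $\sum\nu^{-1}<\infty$. So both operators are regular.

We use the Morawetz identity $i[p^2,\gamma_1]=2p\cdot m''p-\frac12\Delta^2m$. By \eqref{m}, the right side of \eqref{low} controls $\|\nabla(\jp x^{-1}\beta(p)f)\|^2$. Hardy's inequality bounds the second term on the left. The first term is then bounded because $|x|^{-1}-\jp x^{-1}\leq\jp x^{-1}|x|^{-1}$.

The right side of \eqref{high} controls $\sum a_\nu^2$, where $a_\nu=\|\jp{\nu x}^{-3/4}\nabla\beta_\nu f\|$. The function $\beta_\nu f$ is the convolution of $\nu^{-1}\nabla\beta_\nu f$ with a normalized Schwartz kernel of width $\nu^{-1}$. Therefore
\[
\big\||x|^{-1}\beta_\nu f\big\|_{L^2(s\leq|x|\leq2s)}\leq C\min\big((\nu s)^{1/2},(\nu s)^{-1/4}\big)a_\nu.
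\]
Schur's test in the dyadic parameters $\nu$ and $s$ gives \eqref{high}.
\end{proof}

\begin{prop}\label{ls}
Let $\chi\in C_0^\infty(\R^3)$. For $1\leq s\leq t$,
\begin{gather}
\int_s^t\Big(\cR(u)+\sum_j\|\jp{p_j}^{1/2}\chi(x_j)u\|^2\Big)dt'\leq C(1+t-s)\|u\|^2,\label{ls1}\\
\|u(t)\|_{H^1}^2\leq C\big(\|u(s)\|_{H^1}^2+t\|u\|^2\big).\label{en}
\end{gather}
\end{prop}

\begin{proof}
Dilate $\Gamma^+$ so that it acts on momenta $|p|\geq v$. Let $\Phi$ be the sum of its copies in the relative coordinates of all the distances $r$. For a nucleus at $R(t)$ we use the variables $x_j-R(t)$ and $p_j-\dot R(t)$; this adds to $\D_0\Phi$ a bounded commutator with $\ddot R\cdot x_j$. Hardy's inequality gives $\||x|^{-1}\beta(p/v)\|\leq4v$. So \eqref{id} and \eqref{high} yield
\[
\cR(u)\leq C\frac d{dt}\jp{u,\Phi u}+\frac Cv\cR(u)+Cv^2\|u\|^2.
\]
We fix $v$ large and integrate. This bounds the first term in \eqref{ls1}.

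For the second term take the regular operator $\Phi=\jp p^{-1/2}\gamma_1\jp p^{-1/2}$ in the variable $x_j$. Its commutator with the potentials is $O(\cR(u))$, and $\jp{u,\D_0\Phi\,u}$ controls $\|\jp{x_j}^{-3/4}p_j\jp{p_j}^{-1/2}u\|^2$.

Finally, the derivative of $\jp{u,(H-W)u}$ is bounded by $C\sum\cR(u)+Ct^{-2}\|u\|_{H^1}^2$, with a sum over the groups. Gronwall's lemma gives \eqref{en}.
\end{proof}

\section{$L^2$ integrability of the local energy}

Let $\chi\in C_0^\infty(\{\frac14<|x|<4\})$ be real and equal to $1$ for $\frac12\leq|x|\leq2$. Let $Y$ run over the integer powers of $2$, and let $v_0\geq2$. We put
\[
v=v(Y)=\max(v_0,2^{10}Y),\qquad \chi_j=\chi\Big(\frac{x_j}{Yt}\Big),\qquad z_j=p_j-\frac{x_j}t.
\]
The symbol of $z_j$ is also denoted by $z_j$. The local energy in the shell $|x_j|\sim Yt$ has three parts:
\begin{align*}
G_Y&=\frac1{Yt}\sum_j\big\|(v^2+z_j^2)^{-1/4}z_j\chi_ju\big\|^2,\qquad
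F_Y=\frac1v\sum_{i\neq j}\|r_{ij}^{-1}\chi_iu\|^2,\\
K_Y&=\sum_{i\neq j}\Big(\big\|(v^2+p_{ij}^2)^{-1/2}p_{ij}\,r_{ij}^{-1}\chi_iu\big\|^2+\big\|\jp{vx_{ij}}^{-1}r_{ij}^{-1}\chi_iu\big\|^2\Big).
\end{align*}

\begin{Thm}\label{le}
If $v_0$ is large enough, then for all $S\geq1$ and all $Y$,
\[
\int_{\max(S,1/Y)}^\infty(G_Y+F_Y+K_Y)\,dt\leq C\omega(Y)\|u\|^2,\qquad\omega(Y)=1+Y^{-1/2}+Y^{-2}S^{-1}.
\]
\end{Thm}

\subsection{Rescaling}

Let $\|u\|=1$. In the proof, the constants $C$ do not depend on $Y$, $S$ or $v_0$. Fix $C_1\geq2^{10}$ such that the nuclei stay in $|x|\leq2^{-12}C_1$. By \eqref{ls1}, the times $t\leq C_1/Y$ contribute at most $C\omega(Y)$. We may thus assume $Yt\geq C_1$.

An \emph{error} is a function of $t$ bounded by
\[
C(v_0)\big((Yt)^{-2}\cR(u)+t^{-2}+t^{-1}(Yt)^{-1/2}\big).
\]
By \eqref{ls1}, its integral is at most $C(v_0)\omega(Y)$.

For a given $Y$ we take $vx$ and $v^2t$ as new variables, and call them $x$ and $t$ again. The Coulomb potentials are then multiplied by $\lambda=1/v$. The shell has radius
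\[
L=\varrho t\geq1,\qquad \varrho=Y/v\leq2^{-10}.
\]
The measures $G_Ydt$, $F_Ydt$, $K_Ydt$ become $G\,dt$, $F\,dt$, $K\,dt$. Here $G$ and $K$ are given by the above formulas with $v=1$ and with $L$ in place of $Yt$, and $F=\lambda\sum\|r_{ij}^{-1}\chi_iu\|^2$. In the new variables the following are errors: $L^{-2}\cR(u)$, $\lambda^{-2}L^{-2}$, $t^{-1}L^{-1/2}$, and the commutator of $W$ with a regular operator.

A \emph{shell cut-off} is a function $\theta_j=\theta(x_j/L)$ with $\theta\in C_0^\infty(\{2^{-6}<|x|<2^6\})$. We fix $\theta$ equal to $1$ for $\frac18\leq|x|\leq8$, and $\tilde\theta$ equal to $1$ near the support of $\theta$. Let $\tilde G\,dt$ be the sum of $G_{Y'}dt$ over $2^{-6}Y\leq Y'\leq2^6Y$, and define $\tilde F$ and $\tilde K$ likewise.

The commutator of a shell cut-off with $z_j\jp{z_j}^{-1/2}$ or $p_{ij}\jp{p_{ij}}^{-1}$ is $O(L^{-1})$. Hence, if $\chi_i$ is replaced in $G$, $F$ or $K$ by any shell cut-off, the result is bounded by $C\tilde G$, $C\tilde F$ or $C\tilde K$, plus an error. Conversely, to bound $F$ and $K$ up to errors we may replace $\chi_i$ by $\theta_i\theta_j$, because $r_{ij}\geq L/8$ on the support of $\chi_i(1-\theta_j)$.

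Fix $i\neq k$ and a set $\mathcal A$ of two or three electrons containing $i$ and $k$. Define
\[
d^{-1}=L^{-1}+\sum\jp{x_{ll'}}^{-1},\qquad
E_0=\frac{\jp{x_{ik}}}{\jp{x_{ik}}+L},\qquad
E_{ll'}=\frac{\jp{x_{ik}}}{\jp{x_{ik}}+\jp{x_{ll'}}}\,\frac{\xi_{ll'}}{\jp{\xi_{ll'}}},
\]
where $l<l'$ run over $\mathcal A$. Let $\cS$ be the class of symbols in the variables of $\mathcal A$ with $|\partial_x^\alpha\partial_\xi^{\alpha'}\phi|\leq C_{\alpha\alpha'}d^{-|\alpha|}$. In this class the Weyl calculus and the sharp G{\aa}rding inequality hold with gain $d^{-1}$ \cite[Chapter 18]{Hor}. The next result is proved in Section 7.

\begin{prop}\label{coll}
Let $\Phi=\tilde\theta_i\Phi_1\tilde\theta_i+\tilde\theta_k\Phi_2\tilde\theta_k$, where $\Phi_1$ and $\Phi_2$ have real symbols in $\cS$. Let $\phi$ be real and equal to the symbol of $\Phi$ modulo $d^{-1}\cS$. Suppose that, for a constant $a\geq0$,
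\begin{equation}\label{cond}
\frac{x_{ik}}{\jp{x_{ik}}}\cdot(\nabla_{\xi_i}-\nabla_{\xi_k})\phi\geq a\theta_i^2\theta_k^2-C\Big(d^{-1}+E_0+\sum|E_{ll'}|\Big).
\end{equation}
Then
\[
\jp{u,i[\lambda r_{ik}^{-1},\Phi]u}\geq a\lambda\|r_{ik}^{-1}\theta_i\theta_ku\|^2-C\lambda^{1/4}(\tilde F+\tilde K)-CL^{-2}\cR(u).
\]
\end{prop}

\subsection{Proof of Theorem \ref{le}}

Fix a final time $S'$. Let $[G]_Y$, $[F]_Y$, $[K]_Y$ be the integrals from $\max(S,1/Y)$ to $S'$ in the original variables, and let $A_Y$ be their sum. Since $u$ is bounded in $H^1$ on $[1,S']$, we have $\sup_YA_Y<\infty$.

\medskip
\emph{Step 1: an escape function.} Let $g\geq0$ be smooth, radial and convex. We take $g=0$ for $|x|\leq\frac18$, $g''>0$ for $\frac14\leq|x|\leq4$, and $g-|x|$ constant for $|x|\geq8$. For one electron put
\[
\gamma=D_0\big(Lg(x/L)\big),\qquad
\phi=\Big(C_0+\frac\gamma{\jp\xi}\Big)\kappa\Big(\frac{|x|}{t\jp\xi}\Big)-C_0.
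\]
Here $C_0\geq\sup|\gamma|/\jp\xi$, and $\kappa$ is smooth and non-increasing, with $\kappa=1$ on $[0,2]$ and $\kappa=0$ on $[3,\infty)$.

We have $D_0\gamma=L^{-1}z\cdot g''(x/L)z\geq0$. The factor $\kappa$ is also non-decreasing along free trajectories, since $|x|/t$ decreases when $|x|/t\geq2\jp\xi$. Therefore
\[
D_0\phi\geq C^{-1}L^{-1}\chi(x/L)^2|z|^2/\jp z.
\]
The symbol $\phi$ vanishes for $|x|\leq L/8$ and is constant for $|x|\geq3t\jp\xi$. Moreover,
\begin{equation}\label{symb}
|\partial_x^\alpha\partial_\xi^{\alpha'}\phi|\leq C_{\alpha\alpha'}|x|^{-|\alpha|}\big(\jp\xi+|x|/t\big)^{-|\alpha'|},
\end{equation}
and $|x|\jp\xi^{-1}D_0\phi$ satisfies the same bounds.

By a dyadic partition of unity in $x/t$, write $\phi=\sum_{Y'\geq Y/16}\phi_{Y'}$. Here $\phi_{Y'}$ is supported where $|x|$ is within a factor $2$ of the radius of the shell $Y'$. Let $\Phi_{Y'}$ be the sum over the electrons of $\Op(\phi_{Y'})$, multiplied on both sides by the cut-off $\theta$ of that shell. Then $\Phi=\sum\Phi_{Y'}$ is bounded, and the cut-offs change $\D_0\Phi$ by $O(L^{-2})$. The sharp G{\aa}rding inequality gives
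\[
\jp{u,\D_0\Phi\,u}\geq C^{-1}G-CL^{-2}.
\]
The commutators of $\Phi$ with $W$ and with the nuclear potentials are errors.

For the repulsion we apply Proposition \ref{coll} to $\Phi_{Y'}$ in the rescaled variables of $Y'$, with $\mathcal A=\{i,k\}$. By \eqref{symb}, the symbol $\phi_{Y'}(x_i,\xi_i)+\phi_{Y'}(x_k,\xi_k)$ is uniformly in $\cS$, and each $x$-derivative gains the inverse radius of the shell. The left side of \eqref{cond} contains the difference of the values of $\nabla_\xi\phi_{Y'}$ at $(x_i,\xi_i)$ and at $(x_k,\xi_k)$. This difference is $O(E_0+|E_{ik}|)$, so \eqref{cond} holds with $a=0$. The errors are summable in $Y'$. Integrating $\frac d{dt}\jp{u,\Phi u}$, we obtain
\begin{equation}\label{s1}
[G]_Y\leq C(v_0)\omega(Y)+C\sum_{Y'\geq2^{-10}Y}v(Y')^{-1/4}A_{Y'}.
\end{equation}

\medskip
\emph{Step 2: low relative momenta.} For $i<j$ put $\Theta=\theta_i\theta_j$, $\tilde\Theta=\tilde\theta_i\tilde\theta_j$, $\mu(x)=\frac12x\cdot\nabla m(x)$, and
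\[
\Phi_{ij}=\Theta\Gamma^-\Theta+\tilde\Theta\Op(h)\tilde\Theta,\qquad
h=\mu(x_{ij})\sum_{l=i,j}\nabla_{x_l}(\Theta^2)\cdot\frac{z_l}{\jp{z_l}}.
\]
Here $\Gamma^-$ acts in the variables $(x_{ij},p_{ij})$. The principal symbol of $\Phi_{ij}$ is
\[
\phi_{ij}=\Theta^2\sigma+h,\qquad\sigma=\beta(\xi_{ij})^2\,\nabla m(x_{ij})\cdot\xi_{ij}.
\]
It is symmetric in $i$ and $j$.

The term $h$ cancels the part of $\sigma D_0\Theta^2$ which is linear in $z=(z_i,z_j)$. Indeed, on the support of $\Theta$ we have
\begin{gather*}
D_0\Theta^2=\sum_l\nabla_{x_l}(\Theta^2)\cdot z_l,\qquad\sigma=\mu/t+O(\min(1,|z|)),\\
D_0\frac{z_l}{\jp{z_l}}=-\frac{z_l}{t\jp{z_l}^3},\qquad D_0\frac{x_l}L=\frac{z_l}L,\qquad
D_0\frac\mu L=\frac{(z_i-z_j)\cdot\nabla\mu}L+\frac{x_{ij}\cdot m''x_{ij}}{2Lt}.
\end{gather*}
With \eqref{m}, this gives
\[
|\sigma D_0\Theta^2+D_0h|\leq CL^{-1}|z|^2/\jp z+Ct^{-1}L^{-1/2}.
\]
The symbol on the left is the principal symbol of $\D_0\Phi_{ij}-\Theta(\D_0\Gamma^-)\Theta$ in the class $L^{-1}\jp z\cS$. Up to errors, the lower order terms and the G{\aa}rding remainder contribute at most
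\[
CL^{-1}\big\|d^{-1/2}\jp z^{1/2}\tilde\Theta u\big\|^2.
\]
We use $\jp z^{1/2}-1\leq C|z|\jp z^{-1/2}$ and
\[
L^{-1}\jp{x_{ij}}^{-1}\leq\lambda^{5/4}r_{ij}^{-2}+\lambda^{-5/4}L^{-2}.
\]
We find, up to an error,
\begin{equation}\label{free}
\jp{u,\D_0\Phi_{ij}u}\geq\jp{\Theta u,(\D_0\Gamma^-)\Theta u}-C\tilde G-C\lambda^{1/4}\tilde F.
\end{equation}

The commutators of $\Phi_{ij}$ with $W$ and with the nuclear potentials are errors. We now commute $\lambda r_{ik}^{-1}$ with $\sum\Phi_{ll'}$.

For $\Phi_{ik}$, condition \eqref{cond} holds with $a=1$. Indeed, differentiating the last factor $\xi_{ik}$ of $\sigma$ gives $\Theta^2\beta^2\,x_{ik}\cdot\nabla m/\jp{x_{ik}}$, which is at least $\Theta^2\beta^2-d^{-1}$. The functions $1-\beta^2$ and $\nabla\beta$ vanish for $|\xi_{ik}|\leq1$, and $\nabla_\xi h=O(E_0)$.

For $j\neq i,k$ we treat $\Phi_{ij}+\Phi_{kj}$ together, with $\mathcal A=\{i,j,k\}$. In the left side of \eqref{cond} we may replace $\xi_k$ by $\xi_i$, at a cost $O(|E_{ik}|)$. The functions $\nabla_\xi h$ and $\Theta$ are bounded and have Lipschitz constant $O(L^{-1})$ in $x$. So, up to $O(E_0)$, what remains is
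\[
\theta_i^2\theta_j^2\,\frac{x_{ik}}{\jp{x_{ik}}}\cdot\Big(\beta^2(\xi_{ij})\,\delta+(\delta\cdot\xi_{ij})\nabla\beta^2(\xi_{ij})\Big),\qquad
\delta=\tfrac12\big(\nabla m(x_{ij})-\nabla m(x_{kj})\big).
\]
The first term is non-negative, because $m$ is convex. The second is $O(|E_{ij}|)$, because $|\delta|\leq C\min(1,\jp{x_{ik}}/\jp{x_{ij}})$. Thus \eqref{cond} holds with $a=0$.

Let $K^-$ be the sum over $i<j$ of the left side of \eqref{low}, with $x=x_{ij}$ and $f=\Theta u$. By \eqref{low}, \eqref{free} and Proposition \ref{coll},
\begin{equation}\label{s2}
[F]_Y+\int K^-dt\leq C(v_0)\omega(Y)+C\sum_{2^{-6}Y\leq Y'\leq2^6Y}\big([G]_{Y'}+v(Y')^{-1/4}A_{Y'}\big).
\end{equation}

\medskip
\emph{Step 3: high relative momenta.} We use the regular operator $\Theta\Gamma^+\Theta$. By \eqref{id}, its commutator with all the potentials is bounded by $C\tilde F$ plus an error.

The operator $\Gamma^+$ commutes with $p_i+p_j$, and it only couples comparable values of $|p_{ij}|\geq1$. Hence the terms containing $\D_0\Theta$ are bounded by a finite sum of expressions
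\[
CL^{-1}\sum_{l=i,j}\big\|1_{\{|p_l|\geq1\}}\jp{p_l}^{1/2}\theta_l'u\big\|^2,
\]
with shell cut-offs $\theta_l'$. Since $|x_l|/t\leq\frac1{16}$ on their supports, the G{\aa}rding inequality bounds these expressions by $C\tilde G+CL^{-2}$. The remaining term $\Theta(\D_0\Gamma^+)\Theta$ is bounded from below by \eqref{high}. Therefore
\begin{equation}\label{s3}
[K]_Y\leq C(v_0)\omega(Y)+C\int K^-dt+C\sum_{2^{-6}Y\leq Y'\leq2^6Y}\big([G]_{Y'}+[F]_{Y'}\big).
\end{equation}

\medskip
\emph{Step 4: conclusion.} We insert \eqref{s1} in \eqref{s2}, and both in \eqref{s3}. This gives
\[
A_Y\leq C(v_0)\omega(Y)+C\sum_{Y'\geq2^{-22}Y}v(Y')^{-1/4}A_{Y'}.
\]
Let $A^*=\sup_YA_Y/\omega(Y)$, which is finite. Summing geometric series, we get
\[
A^*\leq C(v_0)+Cv_0^{-1/4}(\log v_0)A^*.
\]
For large $v_0$ the last term is absorbed. The resulting bound does not depend on $S'$, and Theorem \ref{le} follows. \qed

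\section{Separation of the outgoing electrons}

Let $I\subset\{1,\dots,N\}$ and $\e>0$. For large $t$ define
\begin{multline}\label{W}
W=\sum_{j\notin I}\Big(1-\beta\Big(\frac{x_j}{3\e t}\Big)\Big)\Big[\sum_{i\in I}\beta\Big(\frac{x_i}{\e t}\Big)\Big(\frac1{r_{ij}}-\frac1{|x_j|}\Big)\\
+\frac Z{|x_j|}-\sum_k\frac{Z_k}{|x_j-R_k+c(t)|}\Big],
\end{multline}
and put $W=0$ for smaller $t$. With $x_I=(x_i)_{i\in I}$, we have
\begin{equation}\label{West}
|\nabla W|\leq Ct^{-2},\qquad|W|\leq Ct^{-2}\big(1+\min(t,|x_I|)\big).
\end{equation}
For large $t$, the Hamiltonians \eqref{H} and \eqref{split} coincide in the region
\begin{equation}\label{reg}
|x_i|\leq\e t\quad(i\in I),\qquad|x_j|\geq6\e t\quad(j\notin I).
\end{equation}

\begin{prop}\label{sep}
(a) For \eqref{H} and for every split Hamiltonian there is a spectral measure $\mathbf E$ on $[0,\infty]^N$ such that
\[
\slim_{t\to\infty}U(0,t)\varphi\Big(\frac{|x_1|}t,\dots,\frac{|x_N|}t\Big)U(t,0)=\int\varphi\,d\mathbf E,\qquad\varphi\in C([0,\infty]^N),
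\]
where $U$ is the corresponding propagator. We call the coordinates $s_j$ of $[0,\infty]^N$ the asymptotic speeds.

(b) Say that a solution has type $(I,\e)$ if $s_i=0$ for $i\in I$ and $s_j>8\e$ for $j\notin I$. Consider the equations given by \eqref{H} and by \eqref{split}, \eqref{W}. For every solution $u_2$ of type $(I,\e)$ of one of them, there is a solution $u_1$ of the other with $\|u_1(t)-u_2(t)\|\to0$.
\end{prop}

\begin{proof}
Let $\varphi_j\in C^\infty(\R^3)$ be radial, and constant near $0$ and near infinity. Let $\eta_j\in C_0^\infty(\R^3\setminus0)$ be equal to $1$ near $\operatorname{supp}\nabla\varphi_j$. We evaluate these functions at $x_j/t$ and put
\[
J_j=\varphi_j+\eta_j\Op\Big(\nabla\varphi_j\cdot\frac{z_j}{\jp{z_j}}\Big)\eta_j,\qquad J=\prod_jJ_j.
\]
The principal symbol of $\D_0J_j$ is
\[
t^{-1}\Big(\big(1-\jp{z_j}^{-3}\big)\nabla\varphi_j\cdot z_j+\jp{z_j}^{-1}z_j\cdot\varphi_j''z_j\Big).
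\]
Hence $\D_0J_j=Q_j^*B_jQ_j+O(t^{-2})$, where $B_j$ is bounded and $Q_j=t^{-1/2}\jp{z_j}^{-1/2}z_j\eta_j$. By \eqref{id}, $[r_{jk}^{-1},J]$ is a sum of two terms $r_{jk}^{-1}\eta_lB\eta_lr_{jk}^{-1}$, with $l\in\{j,k\}$ and $B$ bounded. The commutators with $W$ and with the nuclear potentials are $O(t^{-2})$.

Let $u_1,u_2$ solve the same equation. By Theorem \ref{le}, for large $t$,
\begin{equation}\label{ds}
\Big|\frac d{dt}\jp{u_1,Ju_2}\Big|\leq a_1(t)a_2(t),\qquad\int^\infty a_l^2\,dt\leq C\|u_l\|^2,
\end{equation}
where $a_l$ depends only on $u_l$. So $U(0,t)JU(t,0)$ converges strongly.

The same argument applies to the operator $\eta_jz_j^2\jp{z_j}^{-2}\eta_j$. Its expectation is integrable against $dt/t$, so its limit is zero. It follows that $(J_j-\varphi_j)u(t)\to0$ for every solution. This proves the convergence in (a) for products, and then for all $\varphi$ by the Stone--Weierstrass theorem. The limit is a unital $*$-homomorphism, which gives $\mathbf E$.

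For (b), choose $\varphi_i=1$ near $0$ for $i\in I$, and $\varphi_j=1$ outside the ball of radius $8\e$ for $j\notin I$. We can arrange that the kernel of $J$ is supported, in both variables, in \eqref{reg}. If $H_1,H_2$ are the two Hamiltonians, then $H_1J-JH_2$ is the commutator of the split Hamiltonian with $J$. It involves only pairs inside a group, and Theorem \ref{le} controls these pairs for both equations. So \eqref{ds} holds again, and $U_1(0,t)Ju_2(t)$ converges. Since $(1-J)u_2(t)\to0$, we obtain (b).
\end{proof}

At this stage the value $s_j=\infty$ is still allowed. It will be excluded in Section 6.

\section{The electrons with zero asymptotic speed}

\subsection{Removal of the coupling $W$}

\begin{prop}\label{dec}
Let $U_1,U_2$ be the propagators of \eqref{split} with the potential \eqref{W} and with $W=0$, in either order. Let $u(t)=U_1(t,0)f$ satisfy $s_i=0$ for all $i\in I$. Then $U_2(0,t)u(t)$ converges as $t\to\infty$.
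\end{prop}

The proof rests on the convexity of the size of the ion as a function of time. In this subsection $L=t^{3/4}$, $t\geq t_0$ is large, and $g$ is the function of Step 1 above. We put
\[
n=\sum_{i\in I}Lg(x_i/L),\qquad b=\D_0n,\qquad\Psi(s)=\pi^{-1/2}\int_s^\infty e^{-\sigma^2}d\sigma.
\]
Write $-\Psi'=\psi^2$, with $\psi$ a Gaussian, and $\psi^2(\sigma)=\int k(s)e^{is\sigma}ds$. For self-adjoint $B$ set
\[
\delta_B(A)=\int k(s)\int_0^1e^{i\vartheta sB}Ae^{i(1-\vartheta)sB}\,d\vartheta\,ds.
\]
The derivative of $\Psi(B)$ in the direction $A$ is $-\delta_B(A)$. The operator $\delta_B(A)$ differs from $\psi(B)A\psi(B)$ and from $\psi^2(B)A$ by $O(\|[B,A]\|)$. Consequently,
\begin{equation}\label{mon}
\begin{aligned}
\Psi(B+A)&\leq\Psi(B)+C\|[B,A]\|&&\text{if }A\geq0,\\
\|(\Psi(B+A)-\Psi(B))w\|&\leq C\|[B,A]\|\,\|w\|&&\text{if }Aw=0.
\end{aligned}
\end{equation}

\begin{lem}\label{conv}
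Let $\alpha\geq0$ be an affine function of $t$ on an interval, with $M=\alpha+t|\alpha'|\leq L$. Let $B=\alpha b-\alpha'n+a$, where $a$ is a real constant. For every solution $w$ of a split equation,
\[
\frac d{dt}\jp{w,\Psi(B)w}\leq C\alpha\big(t^{-5/4}\|w\|^2+M^2t^{-9/4}\|w\|_{H^1}^2\big).
\]
\end{lem}

\begin{proof}
We have $\D B=\alpha\D b$ and $\D b=Q+O(t^{-5/4})$. Here, with $\zeta_i=p_i-3x_i/4t$,
\[
Q=\frac1L\sum_{i\in I}\zeta_i\cdot g''\Big(\frac{x_i}L\Big)\zeta_i+\sum_{i<j,\ i,j\in I}\frac{x_{ij}}{r_{ij}^3}\cdot\Big(\nabla g\Big(\frac{x_i}L\Big)-\nabla g\Big(\frac{x_j}L\Big)\Big)\geq0.
\]
So it suffices to compare $\delta_B(Q)$ with $\psi(B)Q\psi(B)\geq0$.

Put $Q_\sigma=e^{i\sigma B}Qe^{-i\sigma B}$. Both operators are averages of $e^{isB/2}Q_\sigma e^{isB/2}$ against measures in $(s,\sigma)$ with Gaussian decay. These measures are even in $\sigma$ and have the same marginal $k(s)ds$. Hence only the second order Taylor remainder of $Q_\sigma$ contributes to the difference.

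The operator $B/M$ has order one. Its vector field is bounded and acts in the same way on all electrons of $I$, so it maps $x_{ij}$ to $O(r_{ij}/L)$. The derivatives of order $l\geq1$ of its coefficients are $O(L^{-l})$. Using $r_{ij}^{-1}\leq C(1+p_i^2)$, we see that $[B,[B,Q]]$ is $O(M^2L^{-3})$ as a form on $H^1$. Also $\|e^{isB}\|_{H^1\to H^1}\leq Ce^{C|s|}$, because $M\leq L$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Let $f_0$ be a Schwartz function and $S\geq t_0$. Let $w(t_0)=f_0$, and let $w$ evolve by $U_1$ up to time $S$ and by $U_2$ afterwards. Then $w$ solves a split equation, and $\|w(t)\|_{H^1}^2\leq Ct$ by \eqref{en}. The constants below depend on $f_0$ but not on $S$.

Fix a large time $\tau$ and put $\eta=\tau^{-1/30}$. We apply Lemma \ref{conv} on $[t_0,\tau]$ to
\[
B=\frac{tb-n}{\tau\eta^2}+\frac1\eta.
\]
By Chebyshev's inequality, $\jp{w,\Psi(B)w}=O(\tau^{-1})$ at time $t_0$. The right side in Lemma \ref{conv} has integral $O(\eta^{-6}\tau^{-1/4})$. Hence, at time $\tau$,
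\begin{equation}\label{past}
\Big\langle w,\Psi\Big(\frac{b-n/\tau+\eta}{\eta^2}\Big)w\Big\rangle\leq C\tau^{-1/20}.
\end{equation}

Let $\tilde w=\tau W\,\big(1-\beta(n/3\eta\tau)\big)w(\tau)$, where $\beta$ is regarded as a function of the radius. By \eqref{West},
\[
\|\tau Ww(\tau)-\tilde w\|\leq C\eta,\qquad\|\tilde w\|\leq C,\qquad\|\tilde w\|_{H^1}^2\leq C\tau.
\]
Choose a smooth function $\nu$ with $\nu(s)\leq s$, $|\nu'|\leq1$, and $\nu(s)=2\eta$ for $s\geq3\eta$. We modify \eqref{past} in three steps. By the first line of \eqref{mon}, we may replace $n/\tau$ by $\nu(n/\tau)$. We may then replace $w$ by $\tilde w$, since the bounded function which multiplies $w$ has gradient $O(1/\eta\tau)$. Finally, $\nu(n/\tau)=2\eta$ on the support of $\tilde w$, so the second line of \eqref{mon} applies. All the commutators involved are $O(\eta^{-4}\tau^{-1})$. Since $\Psi^2\leq\Psi$, we get
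\[
\Big\|\Psi\Big(\frac{b-\eta}{\eta^2}\Big)\tilde w\Big\|\leq C\tau^{-1/40}.
\]

Now evolve $\tilde w$ by $U_1(t,\tau)$ up to a time $\tau'$, and apply Lemma \ref{conv} to
\[
B=\eta^{-2}\big((1-t/\tau')b+n/\tau'-\eta\big).
\]
As $\tau'\to\infty$, $B(\tau)$ tends to $(b-\eta)/\eta^2$ in the strong resolvent sense. At time $\tau'$ we have $\Psi(B)\geq\frac12$ where $n\leq\eta\tau'$. Using \eqref{en} again, we obtain
\[
\limsup_{\tau'\to\infty}\big\|1_{\{n\leq\eta\tau'\}}U_1(\tau',\tau)\tilde w\big\|^2\leq C\tau^{-1/40}.
\]
By assumption, $1_{\{n>\eta\tau'\}}u(\tau')\to0$. Thus $|\jp{u(\tau),\tilde w}|\leq C\tau^{-1/80}$. For $\tau>S$ it follows that
\[
\Big|\frac d{d\tau}\jp{u,w}\Big|=|\jp{u,Ww}|\leq C\tau^{-1-1/80}.
\]
Therefore, for all $t\geq S$,
\[
\|u(t)-w(t)\|^2\leq\|u(t_0)-f_0\|^2+CS^{-1/80}.
\]
For these $t$ the vector $U_2(0,t)w(t)$ is constant. Choosing first $f_0$ and then $S$, we see that $U_2(0,t)u(t)$ satisfies the Cauchy criterion.
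\end{proof}

\subsection{States with zero speed are bound}

This is the only place where the periodicity is used.

\begin{prop}\label{bound}
For the Hamiltonian \eqref{H}, the range of $\mathbf E(\{0\})$ is the closed span of the eigenvectors of $U(T,0)$.
\end{prop}

\begin{proof}
An eigenvector has a precompact orbit, so all its speeds vanish. Let $u$ be a solution whose speeds vanish and such that $u(0)$ is orthogonal to all eigenvectors. We must show that $u=0$. We write $w\approx0$ if $S^{-1}\int_S^{2S}\|w(t)\|^2dt\to0$ as $S\to\infty$.

For $S^{-1}\leq Y\leq1$, Theorem \ref{le} gives
\[
\frac1S\int_S^{2S}\Big\|\frac{p_j}{\jp{p_j}}\chi\Big(\frac{x_j}{Yt}\Big)u\Big\|^2dt\leq C\Big(Y^{1/2}+\frac1{YS}\Big).
\]
Here we replaced $z_j$ by $p_j$, at a cost $O(Y)$. We sum the square roots over the shells between the radii $\ell$ and $\e t$. The mass of $u$ in $|x_j|\geq\e t$ tends to zero, and $\e$ is arbitrary. Hence, for large $\ell$,
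\begin{equation}\label{slow}
\limsup_{S\to\infty}\frac1S\int_S^{2S}\Big\|\frac{p_j}{\jp{p_j}}\big(1-\beta(x_j/\ell)\big)u\Big\|^2dt\leq\frac C\ell.
\end{equation}

We prove by downward induction on $I$ that
\begin{equation}\label{ind}
1_{\{|x_I|\leq\ell\}}u\approx0\quad\text{for all }\ell.
\end{equation}
For $I=\varnothing$ this says that $u=0$. Assume \eqref{ind} for all sets which strictly contain $I$.

For a function $f$ of $x_I$, let $\jp{f,u}_I$ be the partial inner product, which is a function of the other variables. For $t=kT+\tau$, with $k$ an integer and $0\leq\tau<T$, put
\[
a_f(t)=\jp{U_I(\tau,0)f,u(t)}_I.
\]
Let $\Pi_\delta$ be the projection on the momenta with $|p_j|\leq\delta$ for all $j\notin I$. The set of the $U_I(\tau,0)f$ is precompact. So \eqref{slow} and the induction hypothesis give $(1-\Pi_\delta)a_f\approx0$ for every $\delta>0$.

Each potential which is not in $H_I$ involves an electron $j\notin I$. For such a potential, $\|\Pi_\delta r^{-1}\|\leq2\delta$ by Hardy's inequality. With $\mathcal M=U_I(T,0)$, Duhamel's formula gives
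\[
\big\|\Pi_\delta\big(a_{\mathcal Mf}(t+T)-a_f(t)\big)\big\|\leq C\delta,\qquad\delta\leq1.
\]
It follows that
\begin{equation}\label{shift}
a_{\mathcal M^lf}(\cdot+lT)-a_f\approx0,\qquad l=1,2,\dots
\end{equation}

Suppose first that $\mathcal Mf=e^{i\vartheta}f$. We average \eqref{shift} over $0\leq l<q$. Up to a term $\approx0$, the function $a_f$ is bounded by
\[
\|f\|\,\Big\|\frac1q\sum_{l<q}e^{-il\vartheta}U(T,0)^lu(0)\Big\|.
\]
This tends to zero as $q\to\infty$, by the mean ergodic theorem.

Suppose next that $f$ is orthogonal to the eigenvectors of $\mathcal M$. By \eqref{shift}, $\|a_f\|^2$ has asymptotically the same time averages as
\[
\frac1q\sum_{l<q}\|a_{\mathcal M^lf}(t)\|^2\leq\|u\|^2\Big(\frac1{q^2}\sum_{l,l'<q}|\jp{\mathcal M^lf,\mathcal M^{l'}f}|^2\Big)^{1/2}.
\]
This tends to zero as $q\to\infty$, by Wiener's theorem.

Thus $a_f\approx0$ for every $f$. The set of the $U_I(0,\tau)f$ is precompact, so $\jp{f,u}_I\approx0$ for every $f$. By \eqref{ls1}, $u$ is bounded in time average in $H^{1/2}_{\rm loc}$ with respect to $x_I$. By Rellich's theorem, $1_{\{|x_I|\leq\ell\}}u$ is then approximated in time average by operators of finite rank in $x_I$ applied to $u$. This proves \eqref{ind}.
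\end{proof}

\section{Proof of Theorem \ref{main}}

We use the completeness theorem for time-independent Coulomb systems \cite{De,SS}; see also \cite[Chapter 6]{DG}. For $H_I^{\rm out}$ it states that the Dollard wave operators of all channels exist and that their ranges span the whole space. A channel consists of a cluster decomposition and of a bound state of each cluster.

Two or more electrons without a nucleus have no bound state, by the virial theorem. So in every channel except the free one, some electron is bound to the origin and has speed zero. In the free channel the speeds are the $|p_j|$, which are almost everywhere non-zero. Hence
\[
\Omega_I^{\rm out}=\slim_{t\to\infty}e^{itH_I^{\rm out}}D_I(t)
\]
is an isometry onto the subspace on which all the speeds for $H_I^{\rm out}$ are non-zero.

For the Hamiltonian \eqref{H}, let $\mathcal H_I$ be the range of
\[
\mathbf E\big(\{s_i=0\text{ for }i\in I,\ 0<s_j\leq\infty\text{ for }j\notin I\}\big).
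\]
Then $L^2(\R^{3N})=\bigoplus_I\mathcal H_I$. The data of the solutions of type $(I,\e)$, $\e>0$, are dense in $\mathcal H_I$.

The split equation with $W=0$ has the propagator $U_I(t,0)\otimes e^{-itH_I^{\rm out}}$. By Proposition \ref{bound}, applied to the ion, the corresponding subspace for this equation is
\[
\mathcal H_I'=\operatorname{Ran}P_I\otimes\operatorname{Ran}\Omega_I^{\rm out}.
\]
Two solutions whose difference tends to zero have the same type. So Propositions \ref{sep}(b) and \ref{dec} can be applied one after the other, in both directions. By density,
\[
\slim_{t\to\infty}U(0,t)\big(U_I(t,0)\otimes e^{-itH_I^{\rm out}}\big)
\]
exists on $\mathcal H_I'$ and is unitary from $\mathcal H_I'$ onto $\mathcal H_I$. Its composition with $P_I\otimes\Omega_I^{\rm out}$ is $\Omega_I$. Thus $\Omega_I$ exists and has range $\mathcal H_I$. \qed

\section{The commutator with the Coulomb repulsion}

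We prove Proposition \ref{coll}, in the rescaled variables of Section 3. Let $\hat\theta$ be a shell cut-off equal to $1$ near the support of $\tilde\theta$. Put $r=r_{ik}$ and $w=r^{-1}\hat\theta_i\hat\theta_ku$, so that $\lambda\|w\|^2\leq C\tilde F$.

\begin{lem}\label{aux}
We have
\[
\|d^{-1}w\|^2+\|E_0w\|^2+\sum\|\Op(E_{ll'})w\|^2\leq C\tilde K+CL^{-2}\cR(u).
\]
\end{lem}

\begin{proof}
Every pair in $\mathcal A$ contains $i$ or $k$, so one of its electrons carries a shell cut-off. For any two such pairs, with relative positions $x$ and $x'$,
\[
\jp{x'}^{-1}|x|^{-1}\leq\jp x^{-1}|x|^{-1}+\jp{x'}^{-1}|x'|^{-1}.
\]
This gives the required bound for $d^{-1}r_{ll'}^{-1}\hat\theta_i\hat\theta_ku$, and in particular for $d^{-1}w$. For $E_0w$ we use $E_0r^{-1}\leq L^{-1}(1+r^{-1})$.

For the last terms, write
\[
\frac{\jp{x_{ik}}}{\jp{x_{ik}}+\jp{x_{ll'}}}\,\frac1r=\frac{\jp{x_{ll'}}}{\jp{x_{ik}}+\jp{x_{ll'}}}\,\frac1{r_{ll'}}+O\Big(\frac1{\jp{x_{ik}}r}+\frac1{\jp{x_{ll'}}r_{ll'}}\Big).
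\]
The two bounded quotients belong to $\cS$, so they commute with $p_{ll'}\jp{p_{ll'}}^{-1}$ modulo $\Op(d^{-1}\cS)$. Up to terms already estimated, $\|\Op(E_{ll'})w\|$ is thus at most $\|p_{ll'}\jp{p_{ll'}}^{-1}r_{ll'}^{-1}\hat\theta_i\hat\theta_ku\|$. The square of this norm is bounded by $C\tilde K+CL^{-2}\cR(u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coll}]
On the supports of $\tilde\theta_i$ and $\tilde\theta_k$ we have $|1-\hat\theta_i\hat\theta_k|\,r^{-1}\leq CL^{-1}$. Since $\Phi_1$ and $\Phi_2$ are regular, \eqref{id} gives
\[
\jp{u,i[r^{-1},\Phi]u}=\jp{w,i[\Phi,r]w}+O(L^{-1}\|w\|+L^{-2}).
\]
Let $q\in\cS$ be the left side of \eqref{cond}. We have $|r-\jp{x_{ik}}|\leq d^{-1}$, and the symbol of $i[\Phi,\jp{x_{ik}}]$ equals $q$ modulo $d^{-1}\cS$. Therefore
\[
\jp{w,i[\Phi,r]w}=\jp{w,\Op(q)w}+O(\|w\|\,\|d^{-1}w\|).
\]

Let $0<\delta\leq1$. By \eqref{cond}, the symbol
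\[
q-a\theta_i^2\theta_k^2+C\delta+C\delta^{-1}\Big(d^{-2}+E_0^2+\sum|E_{ll'}|^2\Big)
\]
is non-negative, and it belongs to $\delta^{-1}\cS$. The remainder in the sharp G{\aa}rding inequality is at most
\[
C\delta^{-1}\|d^{-1/2}w\|^2\leq C\delta\|w\|^2+C\delta^{-3}\|d^{-1}w\|^2.
\]
With Lemma \ref{aux} we obtain
\[
\jp{u,i[r^{-1},\Phi]u}\geq a\|r^{-1}\theta_i\theta_ku\|^2-C\delta\|w\|^2-C\delta^{-3}\big(\tilde K+L^{-2}\cR(u)\big).
\]
It remains to multiply by $\lambda$ and to take $\delta=\lambda^{1/4}$.
\end{proof}

\section{Examples of fields covered by Theorem \ref{main}}

\subsection{The AC-Stark Hamiltonian}

Let $\mathcal E:\R\to\R^3$ be continuous and $T$-periodic, with $\int_0^T\mathcal E\,dt=0$. Consider
\[
H^{\mathcal E}(t)=\sum_j\Big(\frac12p_j^2+\mathcal E(t)\cdot x_j-\sum_k\frac{Z_k}{|x_j-R_k|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}.
\]
There is a $T$-periodic function $c$ with $\ddot c=-\mathcal E$, and it satisfies \eqref{hyp}. The Kramers--Henneberger transformation
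\[
u^{\mathcal E}(t,x)=\exp\Big(i\dot c(t)\cdot\sum_jx_j-\frac{iN}2\int_0^t|\dot c|^2\Big)\,u\big(t,x_1-c(t),\dots,x_N-c(t)\big)
\]
maps the solutions of \eqref{eq} to those of $i\partial_tu^{\mathcal E}=H^{\mathcal E}(t)u^{\mathcal E}$. It is unitary, periodic up to a scalar phase, and a product of one-electron transformations. So Theorem \ref{main} gives asymptotic completeness for $H^{\mathcal E}(t)$. This includes linearly, circularly and elliptically polarized fields of any amplitude and frequency.

\subsection{Spin and statistics}

The propagator does not act on spin, and a permutation of the electrons permutes the operators $\Omega_I$. Hence Theorem \ref{main} restricts to antisymmetric wave functions with spin. For such a normalized state $f$, the probability that exactly $k$ electrons remain bound is $\sum_{|I|=k}\|\Omega_I^*f\|^2$, and these probabilities add up to one.

\end{document}
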